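# On the Isoperimetric Profile of the Hypercube in Every Codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every relative cycle in the hypercube $(0,1)^d$, of any dimension and codimension, bounds a chain whose mass is at most $\frac43$ times its own. No constant smaller than $\frac12$ is possible. In each codimension we find the sharp asymptotics of the dimension-free isoperimetric profile for small masses. We also prove that a free boundary minimal submanifold of the hypercube has volume at least $1$, with equality only for coordinate slices.

## 1. Introduction

A relative $k$-cycle $z$ in a bounded open set $\Omega\subseteq\mathbb R^d$ is a $k$-dimensional surface, possibly singular and with multiplicities, whose boundary lies in $\partial\Omega$. Its filling volume is
$$\operatorname{Fill}(z):=\inf\{\mathbf M(w):\ \partial w=z\text{ in }\Omega\},$$
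where $\mathbf M$ denotes the mass (see Section 2.2). The coefficients may be $\mathbb Z$ or $\mathbb Z_2$. The relative isoperimetric problem in codimension $c:=d-k$ asks for the largest filling volume of a cycle of given mass.

If $\Omega$ is convex, $c=1$ and $z=\partial E$, then $\mathbf M(z)=\operatorname{Per}(E,\Omega)$ and $\operatorname{Fill}(z)=\min\{|E|,|\Omega\setminus E|\}$, so this is the classical problem. On the hypercube $Q=Q_d:=(0,1)^d$, the classical inequalities do not deteriorate as $d\to\infty$. We show that this phenomenon persists in higher codimension.

### 1.1. The relative isoperimetric problem in $(0,1)^d$

We begin with codimension one. Let $I_{Q_d}(\lambda)$ be the least perimeter of a subset of $Q_d$ of volume $\lambda$, and let $I_\gamma$ be the Gaussian isoperimetric profile. Hadwiger [Had72] proved that $I_{Q_d}(\frac12)=1$. Barthe and Maurey [BM00] proved that
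$$I_{Q_d}\ge\sqrt{2\pi}\,I_\gamma. \tag{1.1}$$
In particular $\operatorname{Fill}(\partial E)\le\frac12\mathbf M(\partial E)$ for every $d$.

Glaudo [Gla23] showed that $I_{Q_d}=1$ near $\frac12$, and that (1.1) stays strict as $d\to\infty$ for $\lambda\notin\{0,\frac12,1\}$. Yu made the neighborhood of $\frac12$ independent of $d$ [Yu26]. He also proved (see [Yu25] and [Yu26, Section 1.2]) that
$$\inf_d I_{Q_d}\le\pi I_\gamma, \tag{1.2}$$
and that the two sides are asymptotic as $\lambda\to0$. The case $d=3$ was recently solved [Ope26, DLL26]; see [Mil24] for earlier progress.

Much less is known for $c\ge2$. The method of Federer and Fleming [FF60] gives $\operatorname{Fill}(z)\le C(d)\mathbf M(z)$. Guth [Gut07] estimated the profile of every rectangular box, again up to constants depending on $d$. Filling inequalities for the discrete cube are due to Gromov [Gro10] and Dotterrer [Dot12]. They count cells, and replacing the Euclidean mass with a cell count can lose a factor $\binom dk^{1/2}$.

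To our knowledge, no bound independent of both $d$ and $k$ was available. Our main result provides one.

**Theorem 1.1.** *Let $0\le k<d$. Every relative $k$-cycle $z$ in $(0,1)^d$ satisfies*
$$\operatorname{Fill}(z)\le\tfrac43\,\mathbf M(z).$$
*Every relative $k$-cycle $z$ in a box $\prod_j(0,\ell_j)$ with $\ell_1\le\dots\le\ell_d$ satisfies*
$$\operatorname{Fill}(z)\le6\,\ell_{k+1}\mathbf M(z).$$

Both bounds are optimal up to a universal factor, for every $d$, every $k$ and every box. Indeed, let $z$ be the slice through the center parallel to the first $k$ axes. Almost every section of a filling, with $x_1,\dots,x_k$ fixed, contains a path from the center of the section to its boundary. Hence $\operatorname{Fill}(z)\ge\frac12\ell_{k+1}\mathbf M(z)$.

For small cycles, the Gaussian gain in (1.1) appears in every codimension. Define the dimension-free profile
$$\mathcal F_c(m):=\sup\{\operatorname{Fill}(z):\ d\ge c,\ z\text{ a relative $(d-c)$-cycle in }Q_d,\ \mathbf M(z)\le m\}.$$

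**Theorem 1.2.** *Let $c\ge1$ and $0<m<1$. Whenever the denominator is positive,*
$$\mathcal F_c(m)\le\frac{m}{\pi\sqrt{2\log(1/m)}-4\sqrt c}.$$
*The constant $\pi$ is sharp: for every $c\ge1$,*
$$\mathcal F_c(m)\sim\frac{m}{\pi\sqrt{2\log(1/m)}}\qquad\text{as }m\to0.$$

For $c=1$ this recovers Yu's asymptotics. Together, the two theorems determine $\mathcal F_c$ on $(0,1]$ up to a factor depending only on $c$.

Finally, Hadwiger's constant $1$ is the exact threshold for critical points of the volume. Let $\widetilde\Sigma\subseteq\mathbb R^d$ be a nonempty, smooth, properly embedded minimal submanifold without boundary. Suppose it is transversal to the hyperplanes $\{x_j=n\}$, $n\in\mathbb Z$, and invariant under the reflections across them. We call $\Sigma=\widetilde\Sigma\cap Q$ a *free boundary minimal submanifold* of $Q$.

**Theorem 1.3.** *Let $1\le k<d$. Every $k$-dimensional free boundary minimal submanifold $\Sigma$ of $(0,1)^d$ satisfies $\mathcal H^k(\Sigma)\ge1$. Equality holds if and only if $\Sigma$ is obtained by fixing $d-k$ of the coordinates.*

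This is the analogue for the cube of Brendle's theorem for the ball [Bre12]. For hypersurfaces, the inequality follows from [Had72] by passing to parallel hypersurfaces. In higher codimension, the closest result is Klartag's waist inequality [Kla17]. It bounds the largest fiber of a map $Q\to\mathbb R^c$, and does not apply to an individual minimal submanifold.

### 1.2. Open questions

We do not determine the optimal constant in Theorem 1.1. Also, Theorem 1.2 gives no information when $c$ is large compared with $\log(1/m)$.

**Open question 1.1.** Does $\operatorname{Fill}(z)\le\frac12\mathbf M(z)$ hold in $Q$ in every codimension? Does it hold at least when $\mathbf M(z)\le1$?

**Open question 1.2.** Is $\sup_c\mathcal F_c(m)\le Cm/\sqrt{\log(1/m)}$ for $m\le\frac12$?

**Open question 1.3.** Does a linear filling inequality, with a constant depending only on $c$, hold in every isotropic convex body? For $c=1$ this is the Kannan–Lovász–Simonovits problem.

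### 1.3. Methods and organization of the paper

Two standard tools from codimension one do not give Theorem 1.1. The transport to Gaussian space used in [BM00, Gla23] preserves the volume of a set, but it decreases the mass of a lower-dimensional filling, which is the wrong direction. Reflection to a torus also fails, because the torus $(\mathbb R/2\mathbb Z)^d$ contains two points at distance $\sqrt d$.

In Section 3 we construct a random homotopy that zooms into one half of the cube in some of the coordinates. It preserves volume on average and its velocity has mean zero, so only the $c$ normal directions contribute to the cost. Zooming in a fraction $\eta$ of the coordinates sweeps out a relative mass of order $\sqrt{\eta c}$. It multiplies the mass of the cycle by at most $e^{-3\eta c/8}$ on average. The choice $\eta\approx1/c$ gives Theorem 1.1 in Section 4. Averaging over fillings goes back to [FF60, Gro10], and the role of a centered velocity is inspired by the Maurey–Pisier argument [Pis86].

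In Section 5 we prove Theorem 1.2. Following Almgren's strategy [Alm86], we reduce it to a lower bound for the mass of a cycle with bounded mean curvature. That bound is related to the logarithmic Sobolev inequalities of Ecker [Eck00] and Brendle [Bre22]. We prove it by the heat flow, with a Fisher information estimate in the spirit of [LNP15].

In Section 6 we prove Theorem 1.3 by the normal-bundle method of [HK78, Bre22]. The new ingredient is a family of test functions built from $I_\gamma$.

## 2. Notation and preliminaries

### 2.1. Gaussian measure

Let $\varphi$ and $\Phi$ be the standard Gaussian density and distribution function, and let $\varphi_d(x)=\prod_j\varphi(x_j)$. The function $I_\gamma=\varphi\circ\Phi^{-1}$ is concave, and
$$I_\gamma'=-\Phi^{-1},\qquad(\Phi^{-1})'=1/I_\gamma,\qquad I_\gamma(\lambda)\sim\lambda\sqrt{2\log(1/\lambda)}\quad\text{as }\lambda\to0.$$

### 2.2. Chains and mass

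Let $R$ be an open box. A *chain* is a rectifiable current, integral or modulo $2$, of finite mass and supported in $\overline R$; see [Fed69, Chapter 4] and [Fle66]. The mass measure $\|z\|$ of a $k$-chain is $\mathcal H^k$ restricted to a rectifiable set, times a positive integer multiplicity.

We write $z\equiv z'$ if the flat chain $z-z'$ is supported in $\partial R$. Thus $z\equiv z\llcorner R$. A *relative cycle* is a chain $z=z\llcorner R$ with $\partial z\equiv0$, and a *filling* of $z$ is a chain $w$ with $\partial w\equiv z$.

Let $F:[0,T]\times\overline R\to\overline R$ be Lipschitz, with $F_t(\partial R)\subseteq\partial R$ for all $t$. For a relative cycle $z$, the homotopy formula gives
$$\partial F_\#([0,T]\times z)\equiv(F_T)_\#z-(F_0)_\#z. \tag{2.1}$$

At $\|z\|$-almost every point, let $P$ and $P^\perp$ be the projections onto the tangent and normal spaces. Let $\tau=\sum_K\tau_Ke_K$ be a unit tangent $k$-vector, where $K$ ranges over the $k$-element subsets of $\{1,\dots,d\}$. Let $\nu$ be a $d\times c$ matrix whose columns form an orthonormal basis of the normal space. Its minor with rows outside $K$ is $\pm\tau_K$, so the Cauchy–Binet formula gives
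$$\det\big(\nu^\top\operatorname{diag}(s)\,\nu\big)=\sum_K\tau_K^2\prod_{j\notin K}s_j. \tag{2.2}$$
In particular $\sum_K\tau_K^2=1$ and $\sum_{K\not\ni j}\tau_K^2=P^\perp_{jj}$.

### 2.3. The logarithmic Sobolev inequality

Equip $\mathbb T:=(\mathbb R/2\mathbb Z)^d$ with its uniform probability measure. For smooth $u>0$ with $\int u=1$,
$$\int_{\mathbb T}u\log u\le\frac1{2\pi^2}\int_{\mathbb T}\frac{|\nabla u|^2}{u}. \tag{2.3}$$
This is the sharp inequality on the circle [Wei80], tensorized.

## 3. Random zooms

We first observe that it suffices to remove a fixed fraction of the mass on average.

**Lemma 3.1.** *Let $A\ge0$ and $0\le B<1$. Suppose that for every relative $k$-cycle $z$ in $R$ there are a random chain $w$ and a random relative cycle $z'$, taking finitely many values, such that*
$$\partial w\equiv z-z',\qquad\mathbb E\,\mathbf M(w)\le A\,\mathbf M(z),\qquad\mathbb E\,\mathbf M(z')\le B\,\mathbf M(z).$$
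*Then $\operatorname{Fill}(z)\le\frac A{1-B}\mathbf M(z)$ for every relative $k$-cycle $z$.*

*Proof.* Fix $C'>A/(1-B)$ and set $C=A+BC'<C'$. Some outcome satisfies $\mathbf M(w)+C'\mathbf M(z')\le C\mathbf M(z)$. Iterating from $z_0=z$, we get $\partial w_i\equiv z_i-z_{i+1}$ and
$$\mathbf M(w_i)+C'\mathbf M(z_{i+1})\le C\mathbf M(z_i).$$
Hence $\mathbf M(z_i)\to0$ and $\sum_i\mathbf M(w_i)\le C\mathbf M(z)$. The chain $\sum_iw_i$ is a filling of $z$. Let $C'\downarrow A/(1-B)$. ∎

For $0\le\theta\le\frac12$ and $0\le s\le1$, define
$$f^+_\theta(s):=\max\{0,\ s-\theta,\ 2s-1\},\qquad f^-_\theta(s):=\min\{1,\ s+\theta,\ 2s\}.$$
These maps fix $0$ and $1$, and equal the identity at $\theta=0$. At $\theta=\frac12$, each of them stretches one half of the interval onto $[0,1]$ and collapses the other half to an endpoint.

Let $R=\prod_j(0,\ell_j)$. Fix a nonempty set $S\subseteq\{1,\dots,d\}$ and numbers $q,\eta\ge0$ with $q+\eta\le1$. Independently, declare each $j\in S$ to be *finished* with probability $q$, *moving* with probability $\eta$, and *waiting* otherwise. The indices outside $S$ are waiting. Choose also independent uniform signs $\epsilon_j$, and set
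$$F_\theta(x)_j:=\ell_j\,f^{\epsilon_j}_{\theta_j}(x_j/\ell_j),\qquad\theta_j:=\begin{cases}0&\text{if $j$ is waiting,}\\ \theta&\text{if $j$ is moving,}\\ \frac12&\text{if $j$ is finished.}\end{cases}$$
This is a Lipschitz homotopy that maps $\partial R$ into itself. We call it a *zoom with parameters $(q,\eta)$*.

**Proposition 3.2** (Cost of a zoom). *Let $z$ be a relative $k$-cycle in $R$. Set $\ell=\max_{j\in S}\ell_j$, $\beta=1-\frac34q$ and $n_K=|S\setminus K|$. Then*
$$\mathbb E\,\mathbf M\big((F_0)_\#z\llcorner R\big)\le\int\Big(\sum_K\tau_K^2\,\beta^{n_K}\Big)^{1/2}d\|z\|, \tag{3.1}$$
$$\mathbb E\,\mathbf M\big(F_\#([0,\tfrac12]\times z)\llcorner R\big)\le\frac{\ell\sqrt\eta}2\int\Big(\sum_K\tau_K^2\,n_K\beta^{n_K-1}\Big)^{1/2}d\|z\|. \tag{3.2}$$

*Proof.* Fix $\theta$ and a point $x\in R$ at which $z$ has a tangent plane. Assume that no $x_j/\ell_j$ equals $\theta$ or $1-\theta$. This assumption excludes a $d\theta\,d\|z\|$-null set, and it excludes nothing when $\theta=0$.

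Say that $j$ *survives* if $0<F_\theta(x)_j<\ell_j$. In that case the $j$-th component $F_j$ is differentiable at $(\theta,x)$, and we set
$$\rho_j=\partial_{x_j}F_j,\qquad a_j=\partial_\theta F_j/\rho_j,\qquad b_j=1/\rho_j.$$
If $j$ does not survive, set $\rho_j=a_j=b_j=0$. The triples $(\rho_j,a_j,b_j)$ are independent, and there are three cases.

- If $j$ is waiting, the triple is $(1,0,1)$.
- If $j$ is moving and $\theta<x_j/\ell_j<1-\theta$, the triple is $(1,-\epsilon_j\ell_j,1)$.
- Otherwise $j$ survives for at most one of the two signs, and for that sign the triple is $(2,0,\frac12)$.

Therefore, for $j\in S$,
$$\mathbb E\rho_j\le1,\qquad\mathbb E[\rho_ja_j]=0,\qquad\mathbb E[\rho_ja_j^2]\le\eta\ell^2,\qquad\mathbb E[\rho_jb_j^2]\le\beta. \tag{3.3}$$

Put $\rho=\prod_j\rho_j$. It is nonzero exactly when $F_\theta(x)\in R$, and then $\nabla F_\theta=\operatorname{diag}(\rho_j)$ and $\partial_\theta F=\nabla F_\theta\,a$. At such points the Jacobian of $F_\theta$ along $z$ is $\rho\sqrt U$, and the Jacobian of $F$ along $[0,\frac12]\times z$ is $\rho\sqrt V$, where
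$$U=\sum_{|K|=k}\tau_K^2\prod_{l\notin K}b_l^2,\qquad V=\sum_{|J|=k+1}(a\wedge\tau)_J^2\prod_{l\notin J}b_l^2.$$

By independence and (3.3), $\mathbb E\rho\le1$ and $\mathbb E[\rho U]\le\sum_K\tau_K^2\beta^{n_K}$.

To estimate $V$, expand the square of $(a\wedge\tau)_J=\sum_{j\in J}\pm a_j\tau_{J\setminus\{j\}}$. The product of the $b_l^2$ involves only indices outside $J$. So each mixed term has a factor $\mathbb E[\rho_ja_j]=0$ in its expectation. Writing $J=K\cup\{j\}$ in the remaining terms, we obtain
$$\mathbb E[\rho V]\le\sum_K\tau_K^2\sum_{j\in S\setminus K}\mathbb E[\rho_ja_j^2]\prod_{l\notin K\cup\{j\}}\mathbb E[\rho_lb_l^2]\le\eta\ell^2\sum_K\tau_K^2\,n_K\beta^{n_K-1}.$$

By Cauchy–Schwarz, $\mathbb E[\rho\sqrt U]\le\mathbb E[\rho U]^{1/2}$ and $\mathbb E[\rho\sqrt V]\le\mathbb E[\rho V]^{1/2}$. The area formula now gives (3.1) and, after integrating in $\theta$, (3.2). ∎

## 4. Proof of Theorem 1.1

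In the cube, all tangent planes can be treated with the same $\eta$. In a box we move only the $k+1$ shortest coordinates. The number of normal directions among them varies along the cycle, so we use a geometric sequence of values of $\eta$.

*Proof of Theorem 1.1.* **The cube.** Take $S=\{1,\dots,d\}$, so that $n_K=c$ for every $K$. Let $F$ be a zoom with parameters $(0,\eta)$. Then $F_0$ is the identity, and $F_{1/2}$ has the law of the initial map of a zoom with parameters $(\eta,0)$. Set
$$w=-F_\#([0,\tfrac12]\times z)\llcorner Q,\qquad z'=(F_{1/2})_\#z\llcorner Q.$$
By (2.1) and Proposition 3.2, the hypotheses of Lemma 3.1 hold with
$$A=\tfrac12\sqrt{\eta c},\qquad B=(1-\tfrac34\eta)^{c/2}.$$
For $c\le2$, take $\eta=1$. Then $A/(1-B)\le1$. For $c\ge3$, take $\eta=3/c$. Then
$$\frac A{1-B}\le\frac{\sqrt3/2}{1-e^{-9/8}}<1.29<\frac43.$$

**Boxes.** Take $S=\{1,\dots,k+1\}$, so that $\ell=\ell_{k+1}$ and $n_K\ge1$ for every $K$.

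At a point of $z$, let $\lambda_1,\dots,\lambda_c\in[0,1]$ be the eigenvalues of $\nu^\top\operatorname{diag}(\mathbf 1_S)\nu$, and let $u=\sum_i\lambda_i\le d$. By (2.2),
$$\sum_K\tau_K^2\beta^{n_K}=\prod_i\big(1-(1-\beta)\lambda_i\big)\qquad\text{for all }\beta.$$
Differentiating in $\beta$ gives, for $0<\beta\le1$,
$$\sum_K\tau_K^2n_K\beta^{n_K-1}=\sum_i\lambda_i\prod_{l\ne i}\big(1-(1-\beta)\lambda_l\big)\le u\,e^{-(1-\beta)(u-1)}. \tag{4.1}$$

Fix an integer $N$ with $2^{-N}\sqrt d\le\frac15$. Assign to the indices $j\in S$ independent times $T_j\in\{0,\dots,N\}$ with $\mathbb P(T_j\le i)=4^{i-N}$. Choose the signs $\epsilon_j$ once, independently of the times.

We run the stages $i=0,\dots,N$ in order. At stage $i$, an index $j\in S$ is finished if $T_j<i$, moving if $T_j=i$, and waiting if $T_j>i$. The stages concatenate to a homotopy starting at the identity. Stage $0$ is a zoom with parameters $(0,4^{-N})$. Stage $i\ge1$ is a zoom with parameters $(q_i,3q_i)$, where $q_i=4^{i-1-N}\le\frac14$.

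Define $w$ and $z'$ from this homotopy as before. At the end, every index of $S$ is finished. So (3.1), with $q=1$ and $n_K\ge1$, gives $\mathbb E\,\mathbf M(z')\le\frac12\mathbf M(z)$. Summing (3.2) over the stages and using (4.1), we get
$$\mathbb E\,\mathbf M(w)\le\frac\ell2\int\Big(\frac15+e^{3/32}\sum_{i=1}^N\psi(q_iu)\Big)d\|z\|,\qquad\psi(y):=\sqrt{3y}\,e^{-3y/8}.$$
The function $\psi$ first increases and then decreases, and the $q_i$ form a geometric progression of ratio $4$. Hence
$$\sum_i\psi(q_iu)\le\max\psi+\frac1{\log4}\int_0^\infty\psi(y)\frac{dy}y=\frac2{\sqrt e}+\frac{\sqrt{8\pi}}{\log4}<4.9.$$
Since $e^{3/32}<1.1$, Lemma 3.1 applies with $A=2.8\,\ell$ and $B=\frac12$. It gives $\operatorname{Fill}(z)\le5.6\,\ell_{k+1}\mathbf M(z)$. ∎

## 5. Proof of Theorem 1.2

The following lemma says that a nonzero chain of small mass must have large mean curvature. We write $\operatorname{div}_PX=\operatorname{tr}(P\nabla X)$.

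**Lemma 5.1.** *Let $1\le k<d$ and $h>0$. Let $z=z\llcorner Q$ be a $k$-chain of mass $m\in(0,1)$. Suppose that*
$$\Big|\int\operatorname{div}_PX\,d\|z\|\Big|\le h\int|X|\,d\|z\| \tag{5.1}$$
*for every smooth vector field $X$ on $\overline Q$ tangent to the faces. Then*
$$\pi\sqrt{2\log(1/m)}<h+4\sqrt c.$$

*Proof.* Extend $\|z\|$ by reflections to a $2\mathbb Z^d$-periodic rectifiable measure $\sigma$ on $\mathbb R^d$. Its mass per period is $2^dm$.

Let $X$ be a smooth periodic vector field. The sum of $gX(g\,\cdot)$ over the $2^d$ coordinate sign changes $g$ is tangent to the faces of $Q$. Applying (5.1) to this sum, we find a periodic field $H$ with $|H|\le h$ such that
$$\int_{\mathbb T}\operatorname{div}_PX\,d\sigma=-\int_{\mathbb T}H\cdot X\,d\sigma. \tag{5.2}$$
The multiplicity of $\sigma$ is at least $1$. So the monotonicity formula [Sim83, §17] gives, for $\sigma$-almost every $x$,
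$$\sigma(B_r(x))\ge e^{-h}\omega_kr^k\qquad\text{for }0<r\le1, \tag{5.3}$$
where $\omega_k$ is the volume of the unit ball of $\mathbb R^k$.

Let $x$ be a random point of $\mathbb T$ with law $\sigma/(2^dm)$, and let $Z$ be an independent standard Gaussian vector. Then $Y=x+\sqrt{2t}\,Z$ has the following density with respect to the uniform probability on $\mathbb T$:
$$u_t(y)=\frac1m\int_{\mathbb R^d}(4\pi t)^{-d/2}e^{-|y-x'|^2/4t}\,d\sigma(x').$$
Set $\mathcal E(t)=\int u_t\log u_t$ and $\mathcal J(t)=\int|\nabla u_t|^2/u_t$. Since $u_t$ solves the heat equation, $\mathcal E'=-\mathcal J$.

We first bound $\mathcal J$. For a smooth periodic field $b$, split the divergence into its tangential and normal parts at $x$:
$$\int b\cdot\nabla u_t=-\mathbb E\operatorname{tr}\big(P\nabla b(Y)\big)-\mathbb E\operatorname{tr}\big(P^\perp\nabla b(Y)\big)=\mathbb E\Big[\Big(H-\frac{P^\perp Z}{\sqrt{2t}}\Big)\cdot b(Y)\Big].$$
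For the first term we used (5.2) with $Z$ fixed. For the second we used Gaussian integration by parts with $x$ fixed. Taking $b=\nabla\log u_t$ and applying Cauchy–Schwarz, we obtain
$$\mathcal J(t)\le\mathbb E\Big|H-\frac{P^\perp Z}{\sqrt{2t}}\Big|^2\le h^2+\frac c{2t}. \tag{5.4}$$

Next we bound $\mathcal E$ from below for small times. Let $\sigma_{x,r}(A)=r^{-k}\sigma(x+rA)$. Then
$$m(4\pi t)^{c/2}u_t(Y)=(2\pi)^{-k/2}\int e^{-|Z-y|^2/2}\,d\sigma_{x,\sqrt{2t}}(y).$$
At almost every $x$, the measures $\sigma_{x,r}$ converge as $r\to0$ to $\mathcal H^k$ on the tangent plane, with multiplicity at least $1$. So the lower limit of the right-hand side, as $t\to0$, is at least $e^{-|P^\perp Z|^2/2}$. By (5.3), its logarithm is at least $-\frac12(|Z|+1)^2-C(k,h)$ for $2t\le1$. Since $\mathcal E(t)=\mathbb E\log u_t(Y)$, Fatou's lemma yields
$$\liminf_{s\to0}\Big(\mathcal E(s)+\frac c2\log(4\pi es)\Big)\ge\log\frac1m. \tag{5.5}$$

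For $0<s<t$, (5.4) and (2.3) give
$$\mathcal E(s)=\mathcal E(t)+\int_s^t\mathcal J\le\frac1{2\pi^2}\Big(h^2+\frac c{2t}\Big)+h^2t+\frac c2\log\frac ts.$$
Letting $s\to0$ and using (5.5), we get
$$\log\frac1m\le\frac{h^2}{2\pi^2}+\frac c{4\pi^2t}+h^2t+\frac c2\log(4\pi et).$$
Write $h=\pi\sqrt c\,r$ and choose $t=1/(2\pi^2(1+r))$. Since $1+\log(2e/\pi)<\frac{25}{16}$, this gives
$$2\log\frac1m\le c\Big(r^2+2r+1+\log\frac{2e}\pi\Big)\le c\Big(r+\frac54\Big)^2.$$
The conclusion follows from $\frac54\pi<4$. ∎

*Proof of Theorem 1.2.* **The upper bound.** Assume that $h:=\pi\sqrt{2\log(1/m)}-4\sqrt c>0$, and let $z$ be a relative cycle with $\mathbf M(z)\le m$. If $k=0$ then $z=0$, so we assume $k\ge1$.

Among $(k+1)$-chains $w$, minimize
$$\mathbf M(z-\partial w)+h\,\mathbf M(w),$$
where both masses are taken in the open cube. The compactness and closure theorems [Fed69, 4.2.16, 4.2.17, 4.2.26], applied locally in $Q$, give a minimizer $w_*$. They also show that $z_*=(z-\partial w_*)\llcorner Q$ is a relative cycle. Comparison with $w=0$ gives
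$$\mathbf M(z_*)+h\,\mathbf M(w_*)\le m. \tag{5.6}$$

Let $\phi_s$ be the flow of a vector field $X$ tangent to the faces. By (2.1), subtracting $\phi_\#([0,s]\times z_*)$ from $w_*$ replaces $z_*$ with $(\phi_s)_\#z_*$. Minimality gives
$$\mathbf M(z_*)\le\mathbf M\big((\phi_s)_\#z_*\big)+hs\int|X|\,d\|z_*\|+o(s)\qquad\text{as }s\downarrow0.$$
Applying this to $\pm X$, we see that $z_*$ satisfies (5.1). Since $\mathbf M(z_*)\le m$, Lemma 5.1 and the choice of $h$ force $z_*=0$. Thus $w_*$ fills $z$, and (5.6) gives $\operatorname{Fill}(z)\le m/h$.

**Sharpness.** For small $m$, define $\lambda<\frac14$ by $\pi I_\gamma(\lambda)=m(1-m)$. Then
$$\lambda\sim\frac m{\pi\sqrt{2\log(1/m)}}\qquad\text{as }m\to0.$$
By (1.2) there are $n$ and $E\subseteq Q_n$ with $|E|=\lambda$ and $\operatorname{Per}(E,Q_n)\le m$. This settles the case $c=1$.

For $c\ge2$, let $p$ be the center of $Q_{c-1}$. Let $z$ be the relative cycle $\partial E\times\{p\}$ in $Q_n\times Q_{c-1}$, which has codimension $c$ and mass at most $m$. It suffices to show that every filling $w$ with $\mathbf M(w)\le\lambda$ satisfies $\mathbf M(w)\ge\lambda-o(\lambda)$.

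Slice $w$ by the distance from $Q_n\times\{p\}$. There is $r\in(0,\frac12)$ at which the slice has mass at most $2\lambda$. Project the part of $w$ at distance less than $r$ onto $Q_n$. The result is a top-dimensional chain, that is, a function $g$ with values in the coefficient group. It satisfies $|\{g\ne0\}|\le\mathbf M(w)$, and the boundary of $g-\mathbf 1_E$ in $Q_n$ has mass at most $2\lambda$.

The set $E'=\{g\ne\mathbf 1_E\}$ therefore satisfies
$$\operatorname{Per}(E',Q_n)\le2\lambda,\qquad\lambda-\mathbf M(w)\le|E'|\le2\lambda.$$
By (1.1) and the concavity of $I_\gamma$,
$$2\lambda\ge\sqrt{2\pi}\,\frac{I_\gamma(2\lambda)}{2\lambda}\,|E'|.$$
Hence $|E'|=o(\lambda)$, uniformly in $n$, and $\mathbf M(w)\ge\lambda-o(\lambda)$. ∎

## 6. Proof of Theorem 1.3

To each point of Gaussian space we associate a function on the cube, and we maximize it over $\Sigma$. The functions are chosen so that the resulting integrals over the normal spaces are Gaussian integrals.

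*Proof of Theorem 1.3.* For $x\in Q$, set $\xi_j=\Phi^{-1}(x_j)$ and $D=\operatorname{diag}(\varphi(\xi_j))$. For $\zeta\in\mathbb R^d$, define
$$g_\zeta(x):=\sum_j\int_{1/2}^{x_j}I_\gamma(s)\big(\zeta_j-\Phi^{-1}(s)\big)\,ds.$$
This function is continuous on $\overline Q$, and we extend it to $\mathbb R^d$ by reflections. With $u=\zeta-\xi$, we have in $Q$
$$\nabla g_\zeta=Du,\qquad\nabla^2g_\zeta=-\operatorname{diag}(1+\xi_ju_j). \tag{6.1}$$

The maximum of $g_\zeta$ over $\widetilde\Sigma$ is attained at some $x\in\overline Q$. We claim that $x\in Q$. Let $\chi$ be one of the summands of $g_\zeta$. Since $I_\gamma(s)/s\to\infty$ and $\Phi^{-1}(s)\to-\infty$ as $s\to0$, we have $(\chi(s)-\chi(0))/s^2\to+\infty$. The analogous statement holds at the endpoint $1$.

Suppose that $x_j\in\{0,1\}$. By transversality there is a smooth curve $\alpha$ in $\widetilde\Sigma$ with $\alpha(0)=x$ and $\alpha_j'(0)\ne0$. Consider
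$$g_\zeta(\alpha(s))+g_\zeta(\alpha(-s))-2g_\zeta(x)\qquad\text{as }s\to0.$$
The coordinates with $x_i\in(0,1)$ contribute $O(s^2)$. The other coordinates contribute nonnegative amounts, and the contribution of the $j$-th, divided by $s^2$, tends to $+\infty$. This contradicts maximality and proves the claim.

On the normal bundle of $\Sigma$, define
$$T(x,y):=\xi+D^{-1}y.$$
If $x$ maximizes $g_\zeta$, then $y=\nabla g_\zeta(x)$ is normal to $\Sigma$, $T(x,y)=\zeta$, and the intrinsic Hessian $\nabla^2_\Sigma g_\zeta(x)$ is nonpositive. So $T$ maps the set
$$\mathcal C:=\{(x,y):\ \nabla_\Sigma^2g_{T(x,y)}(x)\le0\}$$
onto $\mathbb R^d$.

Differentiating the identity $y=\nabla g_\zeta(x)$, with $\zeta=T(x,y)$, gives $D\,d\zeta=dy-\nabla^2g_\zeta\,dx$. In the splitting into tangent and normal directions, this linear map is block triangular. Its diagonal blocks are $-\nabla^2_\Sigma g_\zeta$ and the identity. Since $\det D=\varphi_d(\xi)$,
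$$|\det dT|=\frac{|\det\nabla^2_\Sigma g_\zeta|}{\varphi_d(\xi)}.$$
By minimality and (6.1), the trace of $-\nabla^2_\Sigma g_\zeta$ is $k+\sum_jP_{jj}\xi_ju_j$. Applying $\lambda\le e^{\lambda-1}$ to its eigenvalues, we obtain on $\mathcal C$
$$|\det\nabla^2_\Sigma g_\zeta|\le\exp\Big(\sum_jP_{jj}\xi_ju_j\Big).$$

Set $p_j=P^\perp_{jj}=1-P_{jj}$ and $b_j=p_j\xi_j$. Since $\varphi_d(\xi+u)/\varphi_d(\xi)=e^{-\xi\cdot u-|u|^2/2}$, the area formula yields
$$1=\int_{\mathbb R^d}\varphi_d\le\int_\Sigma\int_{T_x^\perp\Sigma}\exp\Big(-\tfrac12|D^{-1}y|^2-b\cdot D^{-1}y\Big)\,dy\,d\mathcal H^k(x).$$
Completing the square, the inner integral is at most
$$e^{|b|^2/2}\,(2\pi)^{c/2}\det(\nu^\top D^{-2}\nu)^{-1/2}.$$
By (2.2) and the weighted arithmetic–geometric mean inequality,
$$\det(\nu^\top D^{-2}\nu)\ge\prod_j\varphi(\xi_j)^{-2p_j}=(2\pi)^c\exp\Big(\sum_jp_j\xi_j^2\Big).$$
Combining the last three formulas gives
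$$1\le\int_\Sigma\exp\Big(-\frac12\sum_jp_j(1-p_j)\,\xi_j^2\Big)\,d\mathcal H^k\le\mathcal H^k(\Sigma).$$

Suppose that equality holds. Then $p_j(1-p_j)\xi_j^2=0$ on $\Sigma$ for every $j$. If $0<p_j<1$ at some point, then $x_j=\frac12$ on a neighborhood of that point in $\Sigma$. This forces $p_j=1$ there, a contradiction.

Thus every $p_j$ is $0$ or $1$, so $P$ is a locally constant coordinate projection. Each component of $\Sigma$ is therefore a full coordinate slice of $Q$. Such a slice has volume $1$, so there is exactly one component. The converse is clear. ∎
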